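\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\tcal}{\mathcal{T}}
\newcommand{\vt}{\vartheta}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{maincor}{{\sc Corollary}}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{lem}[theo]{{\sc Lemma}}

\begin{document}

\title[Fluctuations of nodal areas]{Variance and limit law of the nodal area distribution of random spherical harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fluctuations of the distribution of areas of the nodal domains of a random spherical harmonic of degree $n$ on the two-sphere. For almost every $t$, the number of domains of rescaled area at most $t$ has variance $(\gamma(t)^2+o(1))\,n^2\log n$, and all these counts are asymptotically multiples of a single Gaussian variable. We prove that $\gamma\neq0$ on a set of positive measure. The variance therefore exceeds, by a logarithm, the order given by the percolation model of nodal domains. Only the law of large numbers was known before. The proof combines a stability estimate for nodal domains with an analysis of the domains that almost attain the Faber--Krahn bound.
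\end{abstract}

\maketitle

This paper concerns the fluctuations of the counting functions
$$N_n(t)=\#\{\Omega:\ |\Omega|\le t\},\qquad N_n(\varphi)=\sum_{\Omega}\varphi(|\Omega|),$$
where $\Omega$ runs over the nodal domains of the Gaussian spherical harmonic $f_n$ of degree $n\ge2$ and $|\Omega|$ is the area. We work on the sphere $S_n$ of radius $\lambda=\sqrt{n(n+1)}$, so that
$$\Delta f_n+f_n=0,\qquad \E f_n(x)f_n(y)=P_n\big(\cos(d(x,y)/\lambda)\big),$$
with $P_n$ the Legendre polynomial. Beliaev and Wigman \cite{BW} proved that the empirical distribution of the areas has a deterministic limit. Its support is $[t_0,\infty)$, where $t_0=\pi j^2$ and $j=2.4048\ldots$ is the first zero of the Bessel function $J_0$. The size and the law of the fluctuations around this limit have remained open. The standard heuristic for nodal domains is the percolation model of Bogomolny and Schmit \cite{BS}. In that model the variance of such a count is proportional to its mean, hence of order $n^2$. We show that the true order is $n^2\log n$.

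Call a weight $\varphi$ on $(0,\infty)$ \emph{admissible} if either it is Lipschitz and decays exponentially, or $\varphi=\one_{(0,t]}$ with $t\notin\tcal$. Here $\tcal$ is a fixed set of Lebesgue measure zero, constructed in Lemma \ref{NULL}. Put
$$h_n=\frac1{24}\int_{S_n}H_4(f_n(x))\,dx,\qquad H_4(u)=u^4-6u^2+3.$$

\begin{maintheo}\label{MAIN}
For every admissible $\varphi$ there is a real number $\gamma(\varphi)$, given by \eqref{GAMMA}, such that
$$\E\big|N_n(\varphi)-\E N_n(\varphi)-\gamma(\varphi)h_n\big|^2=o(n^2\log n).$$
Consequently
$$\Var N_n(\varphi)=(\gamma(\varphi)^2+o(1))\,n^2\log n,\qquad \frac{N_n(\varphi)-\E N_n(\varphi)}{n\sqrt{\log n}}\ \Longrightarrow\ \gamma(\varphi)\,\xi .$$
The convergence in law holds jointly for any finite set of admissible weights, with the same standard Gaussian variable $\xi$.
\end{maintheo}

This would say little if $\gamma$ vanished identically, and no explicit formula is known even for the limiting mean $\nu(\varphi)=\lim \E N_n(\varphi)/4\pi n^2$. The second theorem shows that the logarithm is really present. We write $\gamma(t)=\gamma(\one_{(0,t]})$ and $\varphi_s(t)=e^{-st}$.

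\begin{maintheo}\label{NONZERO}
The function $s\mapsto\gamma(\varphi_s)$ is real analytic on $(0,\infty)$, and
$$\frac{\gamma(\varphi_s)}{\nu(\varphi_s)}=-(1+o(1))\Big(\frac{\log s}{\log\log s}\Big)^2,\qquad s\to\infty .$$
Hence, for every $\delta>0$, it has only finitely many zeros in $[\delta,\infty)$. Moreover $\gamma(t)<0$ on a subset of $(t_0,t_0+\delta)$ of positive measure.
\end{maintheo}

The correlation between $h_n$ and the nodal length of $f_n$ tends to $-1$ \cite{MRW}. So we obtain:

\begin{maincor}
Let $X_n=N_n(\varphi_s)$ with $s$ outside a discrete subset of $(0,\infty)$, or $X_n=N_n(t)$ with $t$ in a certain set of positive measure accumulating at $t_0$. Then $\Var X_n/(n^2\log n)$ has a positive limit, $X_n$ satisfies the central limit theorem, and its correlation with the nodal length tends to $1$ or to $-1$.
\end{maincor}

The total number of nodal domains is the endpoint $s=0$, and we do not determine its variance. The corollary does show that, for suitable $t$ arbitrarily close to $t_0$, the total number and the number of domains of area greater than $t$ cannot both have variance $O(n^2)$. We also leave open whether $\gamma(t)\ne0$ for almost every $t>t_0$.

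The letters $c,C$ stand for positive constants whose values change from line to line. They never depend on $n$. Norms $\|\cdot\|$ of random variables are $L^2$ norms.

\subsection{Sketch of the proof}

Let $\Omega_x$ be the nodal domain containing $x$ and $\alpha(x)=|\Omega_x|$. Then
\begin{equation}\label{PHI}
N_n(\varphi)=\int_{S_n}\Phi(x)\,dx,\qquad \Phi(x)=\frac{\varphi(\alpha(x))}{\alpha(x)} .
\end{equation}
A domain of bounded area can be long, and an analytic field is determined by its values on any disc. So we first need a usable form of locality. In \S\ref{APPROX} we show that, up to an error $\exp(-cM^{1/8})$, the variable $\Phi(x)$ depends only on the angular Fourier modes of $f_n$ about $x$ of order at most $M$.

The modes at two distant points interact, to leading order, only through the wave travelling along the geodesic between them. For this reason the logarithm in the variance comes from one value of the kernel of the fourth Wiener chaos of $\Phi$. That value defines $\gamma(\varphi)$, and subtracting $\gamma(\varphi)h_n$ removes the logarithm. This is done in \S\ref{VARIANCE}.

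In \S\ref{CONSTANT} we compute $\gamma(\varphi_s)$ for large $s$. The weight then selects domains of area close to $t_0$, which are almost discs. About the centre of such a domain, roughly $D=\log s/\log\log s$ nonradial modes are forced to be small, and the square of the radial mode $a_0$ is close to $D$. The fourth chaos coefficient turns out to be, to leading order, the mean of $a_0^4-4Da_0^2+2D^2$, which is $-D^2$.

\subsection{Prior results}

The statistics of nodal counts were first studied by Blum, Gnutzmann and Smilansky \cite{BGS} and by Bogomolny and Schmit \cite{BS}. Nazarov and Sodin \cite{NS1} proved that the total count divided by $n^2$ concentrates exponentially about a positive constant. Their bounds for its variance are $n^\sigma$ from below, with an unspecified $\sigma>0$, and $Cn^{4-2/15}$ from above \cite{NS2}. The law of large numbers in \cite{BW} extends their method to areas. Beliaev, McAuley and Muirhead proved lower bounds for the fluctuations of component counts of the random plane wave at nonzero levels \cite{BMM1}. They also proved a central limit theorem for component counts of fields with rapidly decaying correlations \cite{BMM2}, a class which excludes monochromatic waves.

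Much more is known for quantities with a Kac--Rice representation. Logarithmic variances were found by Wigman \cite{W} for the nodal length, as predicted by Berry \cite{Be} in the plane, and by Cammarota and Wigman \cite{CW} for the number of critical points. Both quantities are asymptotically proportional to $h_n$ \cite{MRW,CM}. Those proofs use explicit chaos coefficients, which are not available for nodal domains. Section \ref{VARIANCE} follows their general scheme. We take from Marinucci and Wigman \cite{MW} the facts
\begin{equation}\label{TRI}
\Var h_n=(1+o(1))\,n^2\log n,\qquad \frac{h_n}{n\sqrt{\log n}}\Longrightarrow \xi .
\end{equation}
The perturbation step in Lemma \ref{STAB} is in the spirit of \cite{NS1}, and the treatment of thin domains there is Landis's growth argument \cite{La}. Domains produced by a dominant radial mode were used in \cite{NS1,IR} to bound the mean count from below. The quadratic form in \S\ref{ROUND} is Rayleigh's \cite{R}.

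\section{Background}

We allow $n=\infty$. Then $S_\infty=\R^2$ and $f_\infty=F$ is the random plane wave, with covariance $J_0(|x-y|)$. We set $\Phi=0$ when $\alpha=\infty$.

\subsection{Local modes}

Fix $x\in S_n$ and a reference direction at $x$. In geodesic polar coordinates,
\begin{equation}\label{MODES}
f_n(r,\theta)=\sum_{|m|\le n}a_m\,u_{n,|m|}(r)e^{im\theta}.
\end{equation}
Here $a_0$ is a real standard Gaussian, $a_1,a_2,\dots$ are complex standard Gaussians, all independent, and $a_{-m}=\bar a_m$. The radial functions are $u_{\infty,m}=J_m$ and, with $\vt=r/\lambda$,
$$u_{n,m}(r)=\sqrt{\frac{(n+m)!}{(n-m)!}}\ \frac{\sin^m\vt}{2^m\,m!}\ {}_2F_1\big(m-n,m+n+1;m+1;\sin^2\tfrac\vt2\big).$$
We put $u_{n,m}=0$ for $m>n$. The hypergeometric factor is a Gegenbauer polynomial divided by its maximum, and $(n+m)!/(n-m)!\le\lambda^{2m}$. Hence
\begin{equation}\label{UB}
|u_{n,m}(r)|\le (r/2)^m/m!\qquad(n\le\infty).
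\end{equation}
Since $(n-l)(n+l+1)=\lambda^2-l(l+1)$, the $i$th term of the series for $u_{n,m}$ is the $i$th term of the series for $J_m$ times a factor in $[0,1]$. This factor equals $1-O((m+i)^3(1+r^2)n^{-2})$. Summing over $m$ and $i$ gives
\begin{equation}\label{CLOSE}
\sum_{m\ge0}\ \sup_{r\le R}|u_{n,m}(r)-J_m(r)|\le Ce^{2R}n^{-2},\qquad R\le\lambda .
\end{equation}

Let $\fcal_M(x)$ be the $\sigma$-algebra generated by the $a_m$ with $|m|\le M$. It depends only on the axis through $x$. Define a complex linear map $W_x$ on functions of an angle $\omega$ by $W_x(i^{|m|}e^{-im\omega})=a_m$. It is an isometry from (a subspace of) $L^2(d\omega/2\pi)$, and $\overline{W_x(h)}=W_x(h^*)$ with $h^*(\omega)=\overline{h(\omega+\pi)}$. In the plane, with $W=W_0$ and a fixed reference direction,
\begin{equation}\label{TRANSL}
F(z)=W(e_z),\qquad W_z(h)=W(e_zh),\qquad e_z(\omega)=e^{iz\cdot(\cos\omega,\sin\omega)}.
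\end{equation}

\subsection{Covariance of the modes at two points}

Let $n<\infty$ and $k=n+\frac12$. Let $x,y$ be at distance $\lambda\vt$, where $0<\vt\le\pi/2$. At both points use the tangent to the geodesic from $x$ to $y$ as reference direction. For $1\le M\le n$, consider the form
$$B_\vt(h,h')=\E\, W_x(h)\overline{W_y(h')}$$
on trigonometric polynomials of degree at most $M$. Put $\omega_+=0$ and $\omega_-=\pi$.

\begin{lem}\label{COV}
We have $\|B_\vt\|\le\min(1,CM^2(n\vt)^{-1/2})$. For fixed $M$, unit vectors $h,h'$ and $\vt\ge1/n$,
$$B_\vt(h,h')=\frac1{\sqrt{2\pi k\sin\vt}}\sum_\pm e^{\mp i(k\vt-\pi/4)}h(\omega_\pm)\overline{h'(\omega_\pm)}+O_M\big((n\vt)^{-3/2}\big).$$
\end{lem}

\begin{proof}
The bound by $1$ is Cauchy--Schwarz. Up to signs independent of $n$ and $\vt$, the entries $\E\, a_m(x)\overline{a_{m'}(y)}$ are the Wigner functions $d^n_{mm'}(\vt)$; see \cite[Ch.~4]{E}. The function $w=\sqrt{\sin\vt}\,d^n_{mm'}$ satisfies $\int_0^\pi w^2=1/k$ and
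$$w''+(k^2-V)w=0,\qquad V=\frac{m^2+m'^2-2mm'\cos\vt-\frac14}{\sin^2\vt}.$$
We claim that $|d^n_{mm'}|\le CM(n\vt)^{-1/2}$, which gives the first assertion. The claim is trivial if $M^2>n$ or $\vt<M^2/n$. Otherwise, let $G=w^2+w'^2/k^2$. Since $|G'|\le|V|G/k$, the function $G$ varies by a bounded factor on $[M^2/n,\pi/2]$. Test the equation against $\chi^2w$, where $\chi$ is a fixed cutoff supported in $(1,\pi/2)$. This gives $\int\chi^2G\le C\int w^2\le C/n$. So $G\le C/n$ on the whole interval, and the claim follows.

For fixed $m,m'$, write $d^n_{mm'}$ in terms of a Jacobi polynomial. The formula of Hilb's type \cite[Theorem 8.21.12]{Sz} gives
$$d^n_{mm'}(\vt)=\pm\sqrt{\vt/\sin\vt}\ J_{|m-m'|}(k\vt)+O_M\big((n\vt)^{-3/2}\big),$$
with a sign independent of $n$. The signs are identified by letting $n\to\infty$ with $\lambda\vt$ fixed and using \eqref{CLOSE} and \eqref{TRANSL}. The result is
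$$B_\vt(h,h')=\sqrt{\frac\vt{\sin\vt}}\int_0^{2\pi}h\,\overline{h'}\,e^{-ik\vt\cos\omega}\frac{d\omega}{2\pi}+O_M\big((n\vt)^{-3/2}\big).$$
Stationary phase at $\omega_\pm$ finishes the proof.
\end{proof}

\subsection{Wiener chaos}

We refer to \cite{J} for chaos expansions and Wick products. A real, square integrable, $\fcal_M(x)$-measurable variable has an expansion $\Psi(x)=\sum_qI_q(K_q)$, where $K_q$ is a symmetric trigonometric polynomial in $q$ angles. If $\Psi(y)$ is the same function of the modes at $y$, then
\begin{equation}\label{CHAOS}
\Cov(\Psi(x),\Psi(y))=\sum_{q\ge1}q!\,B_\vt^{\otimes q}(K_q,K_q).
\end{equation}
The $q$th term has modulus at most $\|B_\vt\|^q\|I_q(K_q)\|^2$.

Let $p_M(\omega)=\sum_{|m|\le M}e^{im\omega}$. For any $\Psi\in L^2$ define
$$\Gamma_M(\Psi)=\E\big[\Psi\ \wick{|W_x(p_M)|^4}\big].$$
Then $|\Gamma_M(\Psi)|\le CM^2\|\Psi\|$ and $\Gamma_M(\Psi)=\Gamma_M(\E[\Psi|\fcal_M(x)])$. If $\Psi$ is $\fcal_M(x)$-measurable, then
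\begin{equation}\label{VALUE}
\Gamma_{M'}(\Psi)=24\,K_4(0,0,\pi,\pi)\qquad\text{for all }M'\ge M.
\end{equation}
In particular $\Gamma_M(H_4(f_n(x)))=24$.

\subsection{Estimates for eigenfunctions}

Dudley's entropy bound and Gaussian concentration \cite{AT}, applied on unit discs, give
\begin{equation}\label{SUP}
\P\big(\|f_n\|_{C^2(B(x,R))}>u\big)\le CR^2e^{-cu^2},\qquad R\ge1,\ n\le\infty .
\end{equation}
If $\Omega$ is a nodal domain, then $v=|f_n|\one_\Omega$ satisfies $\Delta v\ge-v$ weakly. By the local boundedness of subsolutions \cite[Theorem 4.1]{HL},
\begin{equation}\label{MEAN}
v(p)\le C_0\rho^{-2}\int_{B(p,\rho)}v,\qquad 0<\rho\le1 .
\end{equation}
Applying this at a maximum of $v$, we see that every bounded nodal domain has $|\Omega|\ge1/C_0$ and $\sup v\le C\|v\|_{L^2}$.

We also need the Faber--Krahn inequality in the quantitative form of Allen, Kriventsov and Neumayer. Let $\lambda_1(\Omega)$ be the first Dirichlet eigenvalue, and let $u_\Omega\ge0$ be the $L^2$-normalized eigenfunction, extended by zero.

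\begin{theo}[\cite{AKN}]\label{FK}
If $\Omega\subset\R^2$ is a bounded domain with $t_0\le|\Omega|\le2t_0$, there is a disc $B$ of the same area such that
$$|\Omega\triangle B|^2+\int|u_\Omega-u_B|^2\le C\big(\lambda_1(\Omega)-\lambda_1(B)\big).$$
\end{theo}

A bounded nodal domain of $F$ has $\lambda_1=1$, so its area is at least $t_0$.

\section{Approximation by finitely many modes}\label{APPROX}

Fix $x$ and write $f=f_n$, $\Omega=\Omega_x$, $\alpha=\alpha(x)$.

\begin{lem}\label{STAB}
Let $n\le\infty$, $R,T\ge1$ and $0<\eta\le1$. The following holds outside an event of probability at most $CR^2(\eta^{1/8}+e^{-c\sqrt{R/T}})$. If $\alpha\le T$, then $\Omega\subset B(x,R)$. Moreover, for every continuous $g$ with $|g-f|\le\eta$ on $B(x,R+1)$, the nodal domain of $g$ containing $x$ lies in $B(x,R+1)$ and has area at most $\alpha+\sqrt\eta$.
\end{lem}

\begin{proof}
Put $\tau=\eta^{1/4}+e^{-c_1\sqrt{R/T}}$, with $c_1$ chosen below. We may assume that $\tau$ is small. Let $\Lambda=\tau^{-1/8}$ and consider the conditions
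\begin{enumerate}
\item[(a)] $\|f\|_{C^2(B(x,R+3))}\le\Lambda$;
\item[(b)] no point of $B(x,R+2)$ has both $|f|\le\tau$ and $|\nabla f|\le\tau$;
\item[(c)] $|f(x)|>\eta$, and $\{|f|\le2\eta\}\cap B(x,R+1)$ has area at most $\sqrt\eta$.
\end{enumerate}
If (a) holds and (b) fails, then $|f|+|\nabla f|\le C\tau^{7/8}$ on a disc of radius $\tau$. The vector $(f,\nabla f)$ at a point has bounded density, so the part of $B(x,R+3)$ where this inequality holds has expected area at most $CR^2\tau^{21/8}$. Hence this event has probability at most $CR^2\tau^{5/8}$. Condition (c) fails with probability at most $CR^2\sqrt\eta$, and (a) is controlled by \eqref{SUP}. Assume from now on that (a)--(c) hold, that $\alpha\le T$, and that $f>0$ on $\Omega$.

Suppose $\Omega\not\subset B(x,R)$. Then $\Omega$ contains a point at distance $4i$ from $x$ for each integer $0\le i\le R/4$. One of these points, $y$, satisfies $|\Omega\cap B(y,2)|\le4T/R$. Take $\rho^2=8C_0T/R$ in \eqref{MEAN}. It gives $v(p)\le\frac12\sup_{B(p,\rho)}v$ whenever $B(p,\rho)\subset B(y,2)$. By iteration,
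$$\sup_{B(y,1)}v\le2^{-\lfloor1/\rho\rfloor}\Lambda .$$
Follow the geodesic from $y$ in the direction of $\nabla f(y)$ for a length $|\nabla f(y)|/\Lambda\le1$. Along it $f$ increases, by at least $|\nabla f(y)|^2/2\Lambda$ in total. In particular the geodesic stays in $\Omega$. Therefore
$$f(y)+|\nabla f(y)|\le C\Lambda e^{-c_2\sqrt{R/T}}$$
with an absolute constant $c_2>0$. For $c_1=c_2/2$ the right side is less than $\tau$, contradicting (b). So $\Omega\subset B(x,R)$.

By (b), the flow of $-\nabla f/|\nabla f|^2$ starting on $\partial\Omega$ exists up to time $2\eta$, and it moves points by at most $2\eta/\tau<1$. Let $U$ be the union of $\Omega$ and these flow lines for times in $[0,2\eta)$. Then $U$ is open, $\overline U\subset B(x,R+1)$, and $f=-2\eta$ on $\partial U$. By (c), $|U|\le\alpha+\sqrt\eta$. Since $g(x)>0$ and $g<0$ on $\partial U$, the nodal domain of $g$ containing $x$ lies in $U$.
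\end{proof}

In particular, in the plane $\Omega_x$ is almost surely bounded when its area is finite. Hence $\Phi$ is bounded uniformly in $n\le\infty$.

We use the lemma in two ways. First, let $f'$ be obtained from $f$ by replacing the modes with $|m|>M$ by independent copies, and let $\alpha'$ be the corresponding area. Take $R=\sqrt M$ and $\eta=e^{-M}$. By \eqref{UB}, $\E\sup_{B(x,R+1)}|f-f'|\le Ce^{-2M}$. Applying the lemma to both $f$ and $f'$, we get
\begin{equation}\label{RESAMPLE}
\P\big(\min(\alpha,\alpha')\le T,\ |\alpha-\alpha'|>e^{-M/2}\big)\le CM\exp(-cM^{1/4}T^{-1/2}).
\end{equation}

Second, couple $f_n$ and $F$ by using the same $a_m$ in \eqref{MODES}, and call the two areas $\alpha_n$ and $\alpha_\infty$. Identify discs in $S_n$ and $\R^2$ by polar coordinates. On a disc of radius $R+1$ this changes areas by a factor $1+O(R^2/n^2)$. Take $R=\frac1{10}\log n$ and $\eta=1/n$. By \eqref{CLOSE} and the lemma, applied to both fields,
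\begin{equation}\label{COUPLE}
\P\big(\min(\alpha_n,\alpha_\infty)\le T,\ |\alpha_n-\alpha_\infty|>n^{-1/3}\big)\le C_Te^{-c_T\sqrt{\log n}} .
\end{equation}

\begin{lem}\label{NULL}
There is a set $\tcal$ of measure zero such that, for $t\notin\tcal$, all $M\ge1$ and all $n\le\infty$,
$$\P\big(|\alpha_n-t|\le e^{-M/2}\big)\le C_te^{-c_t\sqrt M}.$$
\end{lem}

\begin{proof}
We have $\int\P(|\alpha_n-t|\le\eta)\,dt\le2\eta$. So the integrand exceeds $\sqrt\eta$ only on a set of measure at most $2\sqrt\eta$. By the Borel--Cantelli lemma, almost every $t$ satisfies
\begin{align*}
\P(|\alpha_\infty-t|\le\eta)&\le C_t\sqrt\eta &&\text{for all }\eta>0,\\
\P(|\alpha_n-t|\le e^{-M/2})&\le C_te^{-M/4} &&\text{for all }n<\infty\text{ and }M\ge8\log n .
\end{align*}
In the remaining range $M<8\log n$, combine \eqref{COUPLE} with the first inequality for $\eta=e^{-M/2}+n^{-1/3}$.
\end{proof}

Put $\Phi_M(x)=\E[\Phi(x)|\fcal_M(x)]$.

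\begin{prop}\label{LOCAL}
For admissible $\varphi$, uniformly in $n\le\infty$,
$$\|\Phi(x)-\Phi_M(x)\|\le C_\varphi\exp(-c_\varphi M^{1/8}).$$
Under the coupling above, $\Phi(x)$ converges in $L^2$ to its planar version as $n\to\infty$. For $n=\infty$ and $\varphi(t)=e^{-s(t-t_0)}$ with $s\ge1$, one can take $C_\varphi=Cs$ and $c_\varphi=c$.
\end{prop}

\begin{proof}
Let $\Phi'$ be computed from $f'$. Then $\|\Phi-\Phi_M\|\le\|\Phi-\Phi'\|$. If $\varphi$ is Lipschitz, so is $\varphi(t)/t$ on the range of $\alpha$. Apply \eqref{RESAMPLE} with $T=M^{1/4}$, and use the decay of $\varphi$ when both areas exceed $T$. This also proves the last sentence, since $\alpha_\infty\ge t_0$. If $\varphi=\one_{(0,t]}$ and $t\le T$, then \eqref{RESAMPLE} gives
\begin{equation}\label{INDIC}
\|\Phi-\Phi_M\|^2\le CM\exp(-cM^{1/4}T^{-1/2})+C\,\P\big(|\alpha-t|\le e^{-M/2}\big),
\end{equation}
and Lemma \ref{NULL} applies. The convergence follows from \eqref{COUPLE}, because $\P(\alpha_\infty=t)=0$ for $t\notin\tcal$.
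\end{proof}

By \eqref{VALUE}, $\Gamma_{M+1}(\Phi)-\Gamma_M(\Phi)=\Gamma_{M+1}(\Phi-\Phi_M)$, and these differences are summable. So for the planar variable $\Phi=\Phi(0)$ we may define
\begin{equation}\label{GAMMA}
\gamma(\varphi)=\lim_{M\to\infty}\Gamma_M(\Phi)=\lim_{M\to\infty}\E\Big[\frac{\varphi(|\Omega_0|)}{|\Omega_0|}\ \wick{|W(p_M)|^4}\Big].
\end{equation}
The proposition and \eqref{PHI} also show that $\nu(\varphi)=\E\,\Phi(0)$.

\section{Variance and limit law}\label{VARIANCE}

Let $n<\infty$. Call $\Psi(x)$ an \emph{invariant field of order $M$} if it is a fixed real, even, square integrable function of the modes $(a_m)_{|m|\le M}$ at $x$, does not depend on the reference direction, and satisfies $\Psi(-x)=\Psi(x)$. Since $f_n(-x)=\pm f_n(x)$, both $\Phi_M$ and $H_4(f_n)$ are examples. Let $\Pi$ be the projection on the chaoses of order at least $4$.

\begin{prop}\label{REDUCE}
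For an invariant field of order $M$,
\begin{align}
\Big\|\int_{S_n}\Pi\Psi(x)\,dx\Big\|&\le CM^4\,n\sqrt{\log n}\ \|\Psi\|,\label{CRUDE}\\
\Big\|\int_{S_n}\Pi\Psi(x)\,dx-\Gamma_M(\Psi)h_n\Big\|&\le C_M\,n\,\|\Psi\|.\label{FINE}
\end{align}
\end{prop}

\begin{proof}
If an invariant field has covariance $r(\vt)$ at distance $\lambda\vt$, then its integral has variance
\begin{equation}\label{VARINT}
16\pi^2\lambda^4\int_0^{\pi/2}r(\vt)\sin\vt\,d\vt .
\end{equation}
For $\Pi\Psi$, formula \eqref{CHAOS} and Lemma \ref{COV} give $|r|\le\min(1,CM^8(n\vt)^{-2})\|\Psi\|^2$. This proves \eqref{CRUDE}.

For \eqref{FINE}, let $\|\Psi\|=1$ and apply \eqref{VARINT} to $\Pi\Psi-\Gamma_M(\Psi)H_4(f_n)/24$. The range $\vt\le1/n$ contributes $O_M(n^2)$. Odd chaoses are absent, and those of order at least $6$ contribute $O_M((n\vt)^{-3})$ to $r$. Let $K$ be the kernel of the fourth chaos. For $\vt\ge1/n$, Lemma \ref{COV} gives
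$$r(\vt)=\frac{24}{(2\pi k\sin\vt)^2}\sum_{\epsilon\in\{\pm1\}^4}e^{-i(\epsilon_1+\dots+\epsilon_4)(k\vt-\pi/4)}\,|K(\omega_{\epsilon_1},\dots,\omega_{\epsilon_4})|^2+O_M\big((n\vt)^{-3}\big).$$
The remainder contributes $O_M(n^2)$ to \eqref{VARINT}. By \eqref{VALUE} we have $K(0,0,\pi,\pi)=0$. Since $K$ is symmetric, all terms with $\sum\epsilon_i=0$ vanish. The other terms contribute $O_M(n^2)$, because integration by parts gives
$$\int_{1/n}^{\pi/2}\frac{e^{ilk\vt}}{\sin\vt}\,d\vt=O(1),\qquad l=\pm2,\pm4 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
The count $N_n(\varphi)$ is even in $f_n$, so its odd chaoses vanish. Its second chaos is a rotation invariant quadratic form. By Schur's lemma it is a multiple of $\int f_n^2-\E\int f_n^2$. But $N_n(\varphi)$ is unchanged when $f_n$ is multiplied by a constant, so it is independent of $\int f_n^2$. Hence the second chaos vanishes too. As $\Phi_n=\Phi$, we have for $M\le n$
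$$N_n(\varphi)-\E N_n(\varphi)=\int_{S_n}\Pi\Phi_M\,dx+\sum_{l=M}^{n-1}\int_{S_n}\Pi(\Phi_{l+1}-\Phi_l)\,dx .$$
By Propositions \ref{LOCAL} and \ref{REDUCE},
$$\big\|N_n(\varphi)-\E N_n(\varphi)-\Gamma_M(\Phi)h_n\big\|\le C_{M,\varphi}\,n+C_\varphi\, n\sqrt{\log n}\sum_{l\ge M}l^4e^{-c_\varphi l^{1/8}} .$$
For fixed $M$, the number $\Gamma_M(\Phi)$ tends to its planar value as $n\to\infty$. Divide by $n\sqrt{\log n}$, let $n\to\infty$, and then let $M\to\infty$. Together with \eqref{TRI}, this gives all the assertions.
\end{proof}

\section{The constant $\gamma$}\label{CONSTANT}

In this section we work in the plane. The parameter $s$ is large and $L=\log s$. The notation $X\lessapprox Y$ means $|X|\le L^CY$, and constants do not depend on $s$.

\subsection{Nearly minimal domains}\label{ROUND}

For $m\ge1$ the first positive zero of $J_m$ exceeds $j$, and $J_m(j)\ge c(j/2)^m/m!$. Put
$$q_m=\frac{2\pi}{J_1(j)^2}\Big(1+\frac{jJ_m'(j)}{J_m(j)}\Big).$$
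The ratio $jJ_m'(j)/J_m(j)$ is the minimum of $\int_0^j(u'^2+m^2u^2/r^2-u^2)\,r\,dr$ subject to $u(j)=1$. So it increases strictly with $m$, and the choice $u=(r/j)^m$ shows that it is at most $m$. For $m=1$ it equals $-1$, because $J_0(j)=0$. Thus
$$0<q_2\le q_m\le Cm\qquad(m\ge2).$$
If $a_m$ are the modes of $F$ about $z$ and $a_0=F(z)\ne0$, define
$$\beta_m=\frac{a_mJ_{|m|}(j)}{a_0},\qquad Q_z=\sum_{|m|\ge2}q_{|m|}|\beta_m|^2 .$$
Call $z$ \emph{round} if
$$\nabla F(z)=0,\qquad |F(z)|\ge e^{-2L^3},\qquad \sup_{B(z,10)}|F|\le L^2,\qquad Q_z\le2L^3/s .$$

\begin{lem}\label{DISC}
{\rm(i)} If $z$ is round, then in polar coordinates about $z$ we have $\Omega_z=\{r<j+\rho(\theta)\}$ with $\rho\lessapprox s^{-1/2}$. Moreover
$$|\Omega_z|=t_0+Q_z+O(s^{-5/4}),\qquad \det\nabla^2F(z)=\tfrac14a_0^2\,\big(1+O(s^{-1/4})\big),$$
and $z$ is the only round point in $\Omega_z$.

{\rm(ii)} Let $\Omega$ be a bounded nodal domain with $|\Omega|\le t_0+L^3/s$ and $\sup_\Omega|F|\ge e^{-L^3}$. Suppose that $|F|\le L^2$ within distance $20$ of $\Omega$. Then $\Omega$ contains a round point.
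\end{lem}

\begin{proof}
Let $B^0\subset B^+\subset B^{10}$ be concentric discs of radii $j$, $j+L^{-4}$ and $10$. We first show that an entire solution of $\Delta g+g=0$ with $|g|\le e^{3L^3}$ on $B^{10}$ satisfies
\begin{equation}\label{NIK}
\|g\|_{C^3(B^+)}\lessapprox\|g\|_{L^2(B^0)}+s^{-1}.
\end{equation}
Write $g=\sum g_mE_m$, where $E_0=J_0(r)$ and $E_m=J_{|m|}(r)e^{im\theta}/J_{|m|}(j)$ for $m\neq0$. These functions are orthogonal and uniformly bounded on $B^0$. By \eqref{UB} and the Bessel recurrences,
$$\|E_m\|_{C^3(B^+)}\le C(1+|m|)^3(1+L^{-4})^{|m|},\qquad \|E_m\|_{L^2(B^0)}\ge c(1+|m|)^{-1/2}.$$
So the terms with $|m|\le L^4$ contribute $\lessapprox\|g\|_{L^2(B^0)}$. For $|m|>L^4$ we have
$$|g_m|\le e^{3L^3}J_{|m|}(j)/J_{|m|}(10)\le Ce^{3L^3}4^{-|m|},$$
and these terms contribute less than $s^{-1}$. This proves \eqref{NIK}.

(i) In place of the last condition of roundness we use only $Q_z\lessapprox1/s$. Centre the discs at $z$. Since $\nabla F(z)=0$, we have $a_{\pm1}=0$. Thus $F/a_0=J_0(r)+g$ with $g=\sum_{|m|\ge2}\beta_mE_m$. By \eqref{NIK}, $\|g\|_{C^3(B^+)}\lessapprox s^{-1/2}$. The Hessian of $J_0(r)$ at $r=0$ is $-\frac12I$, which gives the determinant. Since $J_0>0$ on $[0,1]$ and $J_0'<0$ on $[1,j+1]$, each radius of $B^+$ contains exactly one zero $j+\rho(\theta)$ of $F$, and $\rho\lessapprox s^{-1/2}$.

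Put $b=J_1(j)$, so that $J_0'(j)=-b$ and $J_0''(j)=b/j$. With $g$ and $g_r$ evaluated at $r=j$, Taylor's formula gives
$$\rho=\frac gb+\frac{g^2}{2jb^2}+\frac{gg_r}{b^2}+O(s^{-5/4}).$$
As $g$ has mean zero on this circle,
$$|\Omega_z|=\frac12\int_0^{2\pi}(j+\rho)^2d\theta=t_0+\frac1{b^2}\int_0^{2\pi}(g^2+jgg_r)\,d\theta+O(s^{-5/4}).$$
The middle term on the right is $Q_z$, by Parseval's identity. If $z'$ is another round point of $\Omega_z$, the description of the domain forces $|z-z'|\lessapprox s^{-1/2}$. But $F/a_0$ is strictly concave on a fixed neighbourhood of $z$, so $z'=z$.

(ii) Put $\varepsilon=L^3/s$. A disc with the same area as $\Omega$ has radius $j+O(\varepsilon)$ and first eigenvalue $1-O(\varepsilon)$. Centre our three discs at the centre $z_0$ of the disc in Theorem \ref{FK}. That theorem gives a number $\mu$, with $|\mu|\ge c\|F\|_{L^2(\Omega)}\ge ce^{-L^3}$, such that $g=F/\mu-J_0(|\cdot-z_0|)$ satisfies
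$$\int_{B^0\cap\Omega}g^2\le C\varepsilon,\qquad |B^0\setminus\Omega|\le C\sqrt\varepsilon .$$
Hence $\|g\|^2_{L^2(B^0)}\le C\varepsilon+C\sqrt\varepsilon\sup_{B^0}g^2$. Inserting this in \eqref{NIK} and absorbing the last term, we get $\|g\|_{C^3(B^+)}\lessapprox s^{-1/2}$.

It follows that $F$ has a critical point $z$ with $|z-z_0|\lessapprox s^{-1/2}$ and $F(z)/\mu-1\lessapprox s^{-1/2}$. The first three conditions of roundness hold at $z$. On the circle $|\cdot-z|=j$, the $C^1$ norm of $F/F(z)$ is $\lessapprox s^{-1/2}$, so $Q_z\lessapprox1/s$. Therefore the proof of (i) applies. The disc $B(z,1)\subset\Omega_z$ meets $\Omega$, so $\Omega_z=\Omega$. Finally $Q_z=|\Omega|-t_0+O(s^{-5/4})\le2L^3/s$.
\end{proof}

\subsection{Reduction to a Gaussian integral}

Let $\Phi=e^{-s(\alpha-t_0)}/\alpha$ with $\alpha=|\Omega_0|$. Put $M=\lceil L^{32}\rceil$ and
$$Y_z=\wick{|W(e_zp_M)|^4}\ .$$
By \eqref{TRANSL}, $Y_z$ is $Y_0$ computed for the translated field $F(z+\cdot)$. Proposition \ref{LOCAL} gives
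\begin{equation}\label{TRUNC}
e^{st_0}\gamma(\varphi_s)=\E[\Phi Y_0]+O(e^{-L^3}),\qquad e^{st_0}\nu(\varphi_s)=\E\Phi .
\end{equation}

From now on $a_m$ are the modes about $0$. Let $\E^0$ denote expectation conditioned on $\nabla F(0)=0$, that is, on $a_{\pm1}=0$. We have
$$sQ_0=\sum_{m\ge2}\kappa_m\frac{|a_m|^2}{a_0^2},\qquad \kappa_m=2sq_mJ_m(j)^2=\exp\big(L-2m\log m+O(m)\big).$$
The ratios $\kappa_{m+1}/\kappa_m$ do not depend on $s$ and tend to $0$. Define
$$Z=\E^0\big[a_0^2e^{-sQ_0}\big],\qquad \widetilde\E\,X=Z^{-1}\,\E^0\big[a_0^2e^{-sQ_0}X\big].$$
Restricting to $|a_0|\ge1$ gives
\begin{equation}\label{ZLOW}
Z\ge c\prod_{m\ge2}(1+\kappa_m)^{-1}\ge e^{-CL^2}.
\end{equation}

\begin{lem}\label{PALM}
As $s\to\infty$,
$$\E\Phi=\frac Z{4\pi}\big(1+o(1)\big),\qquad \E[\Phi Y_0]=\frac Z{4\pi}\Big(\frac1{t_0}\int_{|z|<j}\widetilde\E\,Y_z\,dz+o(1)\Big).$$
\end{lem}

\begin{proof}
We prove the second formula. The first is the same argument with $Y_z$ replaced by $1$. Under both $\E$ and $\E^0$, the variable $W(e_zp_M)$ is a centred Gaussian of variance at most $2M+1$. So each fixed moment of $|Y_z|$ is $\lessapprox1$, and $Y_z\lessapprox1$ outside an event of probability $e^{-L^3}$. By Cauchy--Schwarz and \eqref{ZLOW}, events of probability $O(e^{-L^3})$ contribute $o(Z)$ to all the expectations below.

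Suppose that $\Omega_0$ contains no round point. By Lemma \ref{DISC}(ii), either $\alpha>t_0+L^3/s$, in which case $\Phi\le e^{-L^3}$, or one of the following events occurs:
$$|F(0)|<e^{-L^3};\qquad \sup_{B(0,2L^8)}|F|>L^2;\qquad \alpha\le t_0+1\ \text{ and }\ \Omega_0\not\subset B(0,L^8).$$
Each has probability $O(e^{-L^3})$, by \eqref{SUP} and Lemma \ref{STAB}. So we may multiply $\Phi$ by the number of round points in $\Omega_0$, which is $0$ or $1$.

The density of $\nabla F(0)$ at the origin is $1/\pi$. We apply the weighted Kac--Rice formula \cite[Theorem 6.4]{AW}, extended to measurable weights by a monotone class argument, and translate the round point to the origin. This gives
$$\E[\Phi Y_0]=\frac1\pi\int_{\R^2}\E^0\Big[\one_{\{0\text{ is round}\}}\,|\det\nabla^2F(0)|\ \frac{e^{-s(\alpha-t_0)}}\alpha\ \one_{\{z\in\Omega_0\}}\,Y_z\Big]dz+o(Z).$$
When $0$ is round, Lemma \ref{DISC}(i) shows that
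$$|\det\nabla^2F(0)|\,\frac{e^{-s(\alpha-t_0)}}\alpha=\frac{a_0^2e^{-sQ_0}}{4t_0}\big(1+O(s^{-1/4})\big).$$
It also shows that $\one_{\{z\in\Omega_0\}}=\one_{\{|z|<j\}}$ outside a fixed annulus of area $\lessapprox s^{-1/2}$. These two replacements cost $O(L^Cs^{-1/4}Z)+o(Z)$.

It remains to drop the indicator of roundness. If $\nabla F(0)=0$ and $0$ is not round, then either $e^{-sQ_0}\le e^{-2L^3}$, or $|a_0|<e^{-2L^3}$, or $\sup_{B(0,10)}|F|>L^2$. The last two events have conditional probability $O(e^{-L^3})$, since \eqref{SUP} remains true when the modes $a_{\pm1}$ are removed. So this also costs $o(Z)$.
\end{proof}

\subsection{Evaluation of the integral}

\begin{lem}\label{EVAL}
Uniformly in $|z|<j$, we have $\widetilde\E\,Y_z=-(1+o(1))(L/\log L)^2$.
\end{lem}

\begin{proof}
Write $a=|a_0|$. Under $\widetilde\E$, given $a_0$, the modes $a_m$ with $m\ge1$ are independent centred complex Gaussians of variance $1-\delta_m$, where
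$$\delta_0=\delta_1=1,\qquad \delta_m=\frac{\kappa_m}{a^2+\kappa_m}\quad(m\ge2).$$
Put
$$D=D(a)=\sum_{m\in\mathbb Z}\delta_{|m|},\qquad D^*=\sum_{m\in\mathbb Z}(-1)^m\delta_{|m|}.$$
The sequence $\delta_m$ decreases from a fixed index on, so $D^*=O(1)$. The function $D(a)$ is decreasing, and the size of $\kappa_m$ gives
\begin{equation}\label{DSIZE}
D(a)\le C\big(L+\log^+(1/a)\big),\qquad D(a)=(1+o(1))\frac L{\log L}\quad\text{for }1\le a\le L .
\end{equation}

Suppose a Gaussian vector $X$ has mean $\mu$ and covariance $\Sigma-\Theta$. Then
$$\E\,e^{t\cdot X-t\cdot\Sigma t/2}=e^{t\cdot\mu-t\cdot\Theta t/2}.$$
So the mean of a Wick product formed with $\Sigma$ is the corresponding Gaussian moment with mean $\mu$ and formal covariance $-\Theta$. We apply this to $W(e_zp_M)=\sum c_ma_m$ and its conjugate. Here $\sum|c_m|^2=2M+1$, and \eqref{UB} gives
$$c_m=e_z(0)(-i)^{|m|}+O(e^{-M})\qquad\text{for }|m|\le M/2 .$$
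The mean is $c_0a_0$. The entries of $\Theta$ are $\sum|c_m|^2\delta_{|m|}$, together with $\sum c_mc_{-m}\delta_{|m|}$ and its conjugate. If $a\ge e^{-L^3}$, then $\sum_{m>M/2}\delta_m=O(e^{-M})$. Since $|e_z(0)|=1$, in that case
$$\widetilde\E[Y_z\,|\,a_0]=a^4-4Da^2+2D^2-2D^*a^2+D^{*2}+O\big(e^{-M/2}(1+a^4)\big).$$
The range $a<e^{-L^3}$ contributes $o(1)$ to the mean of either side, by \eqref{ZLOW} and \eqref{DSIZE}.

It remains to average over $a$. Under $\widetilde\E$, the variable $u=\log a$ has density proportional to $e^{\psi(u)}$, where
$$\psi(u)=3u-\tfrac12e^{2u}-\sum_{m\ge2}\log(1+\kappa_me^{-2u}).$$
Differentiating,
$$\psi'=D-a^2,\qquad -\psi''=2a^2+4\sum_{m\ge2}\delta_m(1-\delta_m)\le2a^2+2D .$$
Integration by parts gives $\widetilde\E\psi'=0$ and $\widetilde\E\psi'^2=-\widetilde\E\psi''$. That is,
\begin{equation}\label{CONC}
\widetilde\E\,a^2=\widetilde\E\,D,\qquad \widetilde\E\,(a^2-D)^2\le4\,\widetilde\E\,D .
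\end{equation}
By \eqref{DSIZE}, $\psi'\ge\sqrt L$ for $u\le\log2$. So the probability that $u\le-y$ is at most $Ce^{-\sqrt L(y+1/2)}$ for $y\ge0$, and the range $a<1$ contributes $o(1)$ to the moments of $D$. In particular $\widetilde\E a^2=\widetilde\E D\le L$, and $a>L$ has probability at most $1/L$. Using \eqref{DSIZE} again,
$$\widetilde\E\,D^p=(1+o(1))(L/\log L)^p,\qquad p=1,2 .$$
Now write
$$a^4-4Da^2+2D^2=-D^2-2D(a^2-D)+(a^2-D)^2 .$$
By \eqref{CONC} and Cauchy--Schwarz, the last two terms have mean $O((L/\log L)^{3/2})$. The terms containing $D^*$ have mean $O(L/\log L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{NONZERO}]
The asymptotic formula follows from \eqref{TRUNC} and Lemmas \ref{PALM} and \ref{EVAL}. With \eqref{ZLOW}, these also give
\begin{equation}\label{NEG}
e^{st_0}\gamma(\varphi_s)\le-e^{-C(\log s)^2}\qquad\text{for large }s .
\end{equation}

Let $\Phi^t=\one_{\{\alpha\le t\}}/\alpha$. Integrating \eqref{INDIC} in $t$, we obtain for $T\ge1$
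$$\int_0^T\|\Phi^t-\Phi^t_M\|^2\,dt\le CTM\exp(-cM^{1/4}T^{-1/2}).$$
Summing the increments of $\Gamma_M(\Phi^t)$ over $M$, we get $\int_0^T\sup_M|\Gamma_M(\Phi^t)|\,dt\le CT^C$. Also $e^{-s\alpha}/\alpha=s\int_{t_0}^\infty e^{-st}\Phi^t\,dt$. By Fubini's theorem and dominated convergence,
$$\gamma(\varphi_s)=s\int_{t_0}^\infty e^{-st}\gamma(t)\,dt .$$
The right side is holomorphic for $\operatorname{Re}s>0$ and negative for large real $s$. So it has finitely many zeros in $[\delta,\infty)$. Finally, if $\gamma(t)\ge0$ almost everywhere on $(t_0,t_0+\delta)$, the same formula gives $e^{st_0}\gamma(\varphi_s)\ge-C_\delta\, se^{-s\delta}$ for $s\ge1$. This contradicts \eqref{NEG}.
\end{proof}

\begin{thebibliography}{BMM2}

\bibitem[AT]{AT} R. J. Adler and J. E. Taylor, \emph{Random Fields and Geometry}, Springer, 2007.

\bibitem[AKN]{AKN} M. Allen, D. Kriventsov and R. Neumayer, Sharp quantitative Faber--Krahn inequalities and the Alt--Caffarelli--Friedman monotonicity formula, \emph{Ars Inven. Anal.} (2023).

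\bibitem[AW]{AW} J.-M. Aza\"\i s and M. Wschebor, \emph{Level Sets and Extrema of Random Processes and Fields}, Wiley, 2009.

\bibitem[BMM1]{BMM1} D. Beliaev, M. McAuley and S. Muirhead, Fluctuations of the number of excursion sets of planar Gaussian fields, \emph{Probab. Math. Phys.} 3 (2022).

\bibitem[BMM2]{BMM2} D. Beliaev, M. McAuley and S. Muirhead, A central limit theorem for the number of excursion set components of Gaussian fields, \emph{Ann. Probab.} 52 (2024).

\bibitem[BW]{BW} D. Beliaev and I. Wigman, Volume distribution of nodal domains of random band-limited functions, \emph{Probab. Theory Related Fields} 172 (2018); arXiv:1606.05766.

\bibitem[Be]{Be} M. V. Berry, Statistics of nodal lines and points in chaotic quantum billiards: perimeter corrections, fluctuations, curvature, \emph{J. Phys. A} 35 (2002).

\bibitem[BGS]{BGS} G. Blum, S. Gnutzmann and U. Smilansky, Nodal domains statistics: a criterion for quantum chaos, \emph{Phys. Rev. Lett.} 88 (2002), 114101.

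\bibitem[BS]{BS} E. Bogomolny and C. Schmit, Percolation model for nodal domains of chaotic wave functions, \emph{Phys. Rev. Lett.} 88 (2002), 114102.

\bibitem[CM]{CM} V. Cammarota and D. Marinucci, On the correlation of critical points and angular trispectrum for random spherical harmonics, arXiv:1907.05810.

\bibitem[CW]{CW} V. Cammarota and I. Wigman, Fluctuations of the total number of critical points of random spherical harmonics, \emph{Stochastic Process. Appl.} 127 (2017); arXiv:1510.00339.

\bibitem[E]{E} A. R. Edmonds, \emph{Angular Momentum in Quantum Mechanics}, Princeton University Press, 1957.

\bibitem[HL]{HL} Q. Han and F. Lin, \emph{Elliptic Partial Differential Equations}, 2nd ed., Amer. Math. Soc., 2011.

\bibitem[IR]{IR} M. Ingremeau and A. Rivera, A lower bound for the Bogomolny--Schmit constant for random monochromatic plane waves, arXiv:1803.02228.

\bibitem[J]{J} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

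\bibitem[La]{La} E. M. Landis, \emph{Second Order Equations of Elliptic and Parabolic Type}, Amer. Math. Soc., 1998.

\bibitem[MRW]{MRW} D. Marinucci, M. Rossi and I. Wigman, The asymptotic equivalence of the sample trispectrum and the nodal length for random spherical harmonics, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020); arXiv:1705.05747.

\bibitem[MW]{MW} D. Marinucci and I. Wigman, On nonlinear functionals of random spherical eigenfunctions, \emph{Comm. Math. Phys.} 327 (2014); arXiv:1209.1841.

\bibitem[NS1]{NS1} F. Nazarov and M. Sodin, On the number of nodal domains of random spherical harmonics, \emph{Amer. J. Math.} 131 (2009); arXiv:0706.2409.

\bibitem[NS2]{NS2} F. Nazarov and M. Sodin, Fluctuations in the number of nodal domains, \emph{J. Math. Phys.} 61 (2020); arXiv:2006.07730.

\bibitem[R]{R} Lord Rayleigh, \emph{The Theory of Sound}, Vol.~I, 2nd ed., Macmillan, 1894.

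\bibitem[Sz]{Sz} G. Szeg\H o, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.

\bibitem[W]{W} I. Wigman, Fluctuations of the nodal length of random spherical harmonics, \emph{Comm. Math. Phys.} 298 (2010); arXiv:0907.1648.

\end{thebibliography}

\end{document}
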